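\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\bE{{\mathbb E}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\bP{{\mathbf P}}
\def\fE{{\mathbf E}}
\def\fF{{\mathbf F}}
\def\fI{{\mathbf I}}
\def\one{{\mathbf 1}}
\def\cT{{\mathcal T}}
\def\tphi{{\widetilde\phi}}
\def\pr{{\mathrm{pr}}}

\begin{document}
\title{Rigidity of Markov chains over free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over the integers, mixing Markov chains are classified up to measure conjugacy by their entropy. We show that over a nonabelian free group the opposite happens throughout the reconstruction phase: for almost every reconstructible chain, the conjugacy class determines the transition matrices up to a relabeling of the states. The proof rests on a new inequality for the $f$-invariant. We give two applications. There is a continuum of pairwise nonconjugate mixing Markov chains with the same $f$-invariant and the same spectrum, and a typical reconstructible chain remembers the free basis used to define it.
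\end{abstract}

\section{Introduction}

Friedman and Ornstein [FO70] showed that mixing Markov chains over $\Z$ are Bernoulli, so that entropy classifies them. For free groups, Bowen introduced the $f$-invariant [Bo10a], identified it with a form of sofic entropy [Bo10b] and computed it for Markov chains [Bo10c]. He found mixing chains that are not Bernoulli, and in [Bo18] he lists the classification of mixing Markov chains over a free group as a major open problem. This paper solves that problem for almost every chain in the reconstruction phase, the phase in which distant states carry information about the state at the root. In that phase the complete invariant is the chain itself.

To be precise, let $G$ be the free group on $s_1,\ldots,s_r$, where $r\ge2$, and let $S=\{s_1^{\pm1},\ldots,s_r^{\pm1}\}$. Let $\cT$ be the tree with vertex set $G$ and edges $\{g,sg\}$, $s\in S$. The group acts on $\cT$ by right multiplication. Write $G_s$ for the component of $s$ in $\cT-\{e\}$. Then $G_sg$ is the {\em branch} entered by the directed edge $(g,sg)$. This edge {\em leaves} a subtree $\Lambda$ if $g\in\Lambda$ and $sg\notin\Lambda$.

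A {\em Markov chain} $\bP$ over $G$ consists of a finite set $A$, a strictly positive probability vector $\pi$ on $A$, and stochastic matrices $(P_s)_{s\in S}$ with $\pi(a)P_s(a,b)=\pi(b)P_{s^{-1}}(b,a)$. It defines a random $x\in A^G$: choose $x_e$ with law $\pi$ and then, moving away from $e$, choose $x_{sg}$ with law $P_s(x_g,\cdot)$. The law of $x$ is invariant under the shift $(T_gx)_h=x_{hg}$. We denote this action by $T_\bP$.

\begin{defn}
$\bP$ is {\em nonsingular} if every $P_s$ is invertible. A {\em lumping} of $\bP$ onto a chain $\bar\bP$ is a map $q:A\to\bar A$ such that $q_*\pi=\bar\pi$ and $q_*P_s(a,\cdot)=\bar P_s(q(a),\cdot)$ for all $a\in A$ and $s\in S$. If $q$ is bijective then $\bar\bP$ is a {\em relabeling} of $\bP$.
\end{defn}

Let $\Pi(a,b):=\pi(b)$. For $0<\theta\le1$, let $\bP^\theta$ be the chain with transition matrices
$$P_s^\theta:=\theta P_s+(1-\theta)\Pi.$$
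Let $V_s(\theta)\subset\R^A$ be the space of functions $a\mapsto\bE[Z\,|\,x_e=a]$, where $x$ is sampled from $\bP^\theta$ and $Z$ is bounded and measurable with respect to the tail $\sigma$-algebra of $(x_g)_{g\in G_s}$. We will see that $V_s(\theta)$ increases with $\theta$. Put $V_s:=\bigcup_{\theta<1}V_s(\theta)$.

\begin{defn}
States $a,b$ are {\em separated} in $\bP^\theta$ if $u(a)\ne u(b)$ for some $s\in S$ and $u\in V_s(\theta)$. They are {\em stably separated} if this holds for some $\theta<1$. The chain $\bP$ is {\em reconstructible} if some two states are separated in $\bP$. It is {\em completely reconstructible} if every two distinct states are stably separated.
\end{defn}

Equivalently, $a$ and $b$ are separated if the total variation distance between the laws of $(x_g)_{|g|=n}$ given $x_e=a$ and given $x_e=b$ does not tend to zero. So ``reconstructible'' has its usual meaning [EKPS00, Mo01]. Our main result is the following.

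\begin{thm}\label{thm:main}
Let $\bP$ be nonsingular and completely reconstructible. Let $\bP'$ be any Markov chain with at most as many states as $\bP$. Then $T_\bP$ and $T_{\bP'}$ are measurably conjugate if and only if $\bP'$ is a relabeling of $\bP$.
\end{thm}

In particular, this classifies the nonsingular completely reconstructible chains. The hypothesis excludes only a null set of reconstructible chains:

\begin{cor}\label{cor:ae}
Fix $A$ and $\pi$, and put Lebesgue measure on the polytope of Markov chains with these data. Almost every reconstructible chain is nonsingular and completely reconstructible. It is therefore conjugate to no chain on $A$ other than its relabelings.
\end{cor}

For example, consider the Potts chains, where $\pi$ is uniform and $P_s=\lambda I+(1-\lambda)\Pi$ with $\lambda>0$. By symmetry, these are completely reconstructible for every $\lambda$ above the reconstruction threshold. For an example without symmetry, suppose $P_s(a,a)>11/12$ for all $s$ and $a$. These matrices are invertible, and the inequality persists in $\bP^\theta$ for $\theta$ near $1$. Estimate the state at each vertex recursively by a majority vote of three of its children. The error probability stays at most $1/12$ at every depth, because $3(1/6)^2=1/12$. So theorem \ref{thm:main} applies to all such chains.

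We will also prove a version for arbitrary nonsingular chains. Identify two states when they are not stably separated. For a nonsingular chain this is a lumping (lemma \ref{lem:core}). We call its image the {\em core} of $\bP$. From now on, Bernoulli shifts have finite alphabets, and the one-point alphabet is allowed.

\begin{thm}\label{thm:core}
Let $\bP,\bP'$ be nonsingular Markov chains and let $B,B'$ be Bernoulli shifts. If $T_\bP\times B$ and $T_{\bP'}\times B'$ are measurably conjugate then the core of $\bP'$ is a relabeling of the core of $\bP$.
\end{thm}

This does not settle the whole classification problem. The core of a nonreconstructible chain is a point, and conjugacy between two such chains is not treated here.

Earlier work distinguished Markov chains from Bernoulli shifts and their factors. The Ising chain is not a Bernoulli factor above its reconstruction threshold, by an argument of Sly given in [Ly17]. The converse was proved in part in [NSZ22] and in full in [OA26]. Austin, Bowen and Shriver [ABS23] constructed a Markov measure with completely positive sofic entropy and no direct Bernoulli factor. In another direction, Chang [Ch96] showed that a nondegenerate Markov model on a finite tree is determined by its law on the leaves. This suggests recovering $\bP$ from its tail. The obstacle is that tails can depend on the choice of generator; compare [OW75] and [Ly17]. The next theorem overcomes this obstacle.

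An {\em observable} of a measure-preserving action $T$ on $(X,\mu)$ will mean a measurable map $\psi$ from $X$ to a finite set. Write $\psi_g:=\psi\circ T_g$ and $\psi^K:=(\psi_g)_{g\in K}$. It is {\em generating} if $\psi^G$ generates the $\sigma$-algebra of $X$ modulo null sets.

\begin{thm}\label{thm:second}
Let $\bP$ be any Markov chain, let $B$ be a Bernoulli shift and let $T=T_\bP\times B$. Let $\phi$ be the state of the chain at $e$, and let $\xi$ be any generating observable of $T$. For each $s\in S$ and $u\in V_s$ there is a uniformly bounded sequence $(Y_k^{s,u})_{k\ge1}$ of functions of $\xi^{G_s}$ such that
$$\lim_{k\to\infty}\bE\Big[\prod_{j=1}^NY_k^{t_j,u_j}\circ T_{g_j}\Big]=\bE\Big[\prod_{j=1}^Nu_j(\phi_{g_j})\Big]$$
whenever $(g_j,t_jg_j)$, $1\le j\le N$, are distinct edges leaving a finite subtree and $u_j\in V_{t_j}$.
\end{thm}

The proof uses the $f$-invariant. Let $H$ denote Shannon entropy, $I$ mutual information, and $B_n$ the ball of radius $n$ about $e$. Define
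$$F(T,\psi):=H(\psi)-\sum_{i=1}^rI(\psi_e;\psi_{s_i}),\qquad f(T,\psi):=\inf_nF(T,\psi^{B_n}).$$

\begin{thm}[Bowen {[Bo10a, Bo10c]}]\label{thm:bowen}
The number $f(T,\psi)$ is the same for all generating observables $\psi$. It is denoted $f(T)$. If $\psi$ is generating and $\psi^G$ is a Markov chain then $f(T)=F(T,\psi)$.
\end{thm}

We show that $F-f$ controls dependence at all distances, provided the tree is first thinned slightly. Declare each edge of $\cT$ open with probability $p$, independently. Delete the edge $\{e,s\}$ and let $C^-$ and $C^+$ be the open clusters of $e$ and $s$. Set
$$I_s(p):=\bE\big[I(\psi^{C^-};\psi^{C^+})\big].$$
The expectation is over the clusters, and mutual information for infinite sets is the supremum over finite subsets. The function $I_s=I_{s^{-1}}$ is nondecreasing, and $I_s(0)=I(\psi_e;\psi_s)$.

\begin{thm}\label{thm:entropy}
For every action $T$ of $G$ and every observable $\psi$,
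$$\sum_{i=1}^r\int_0^1\big(I_{s_i}(p)-I_{s_i}(0)\big)\,dp\le F(T,\psi)-f(T,\psi).$$
\end{thm}

Section \ref{sec2} proves theorem \ref{thm:entropy}, and section \ref{sec3} uses it to prove theorem \ref{thm:second}. The rigidity statements are deduced in section \ref{sec4}.

\subsection{Application I: entropy and spectrum do not classify}

In [Bo20, \S3.3] it is asked whether spectrally isomorphic mixing Markov chains with equal $f$-invariants must be conjugate. They need not be.

\begin{thm}
There is a continuum of pairwise nonconjugate mixing Markov chains over $G$ that all have the same $f$-invariant and the same Koopman representation as one Bernoulli shift.
\end{thm}

\begin{proof}
Fix $\lambda_0$ with $(2r-1)^{-1}<\lambda_0<(2r-1)^{-1/2}$. Mossel [Mo01] proved that, as $(2r-1)\lambda_0>1$, the $q$-state Potts chain with parameter $\lambda_0$ is reconstructible for all large $q$. Fix such a $q$. For $\lambda_0<\lambda<(2r-1)^{-1/2}$, the Potts chain $\bP_\lambda$ is nonsingular and equal to its core. Since $f(T_{\bP_\lambda})\le\log q$, there is a nontrivial Bernoulli shift $B_\lambda$ such that the Markov chain $T_{\bP_\lambda}\times B_\lambda$ has $f$-invariant $1+\log q$. These chains are pairwise nonconjugate by theorem \ref{thm:core}.

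If $u$ and $v$ have mean zero and depend on finitely many coordinates then $\bE[u\cdot(v\circ T_g)]=O(\lambda^{|g|})$. So the action is mixing, and these matrix coefficients are square summable. A square summable positive definite function is a coefficient of the regular representation [Di77, 13.8.6]. Hence the Koopman representation on mean zero functions embeds in a countable multiple of the regular representation. It also contains such a multiple, which comes from $B_\lambda$. So the two are isomorphic.
\end{proof}

\subsection{Application II: the action remembers the free basis}

For an automorphism $\omega$ of $G$, let $T^\omega_g:=T_{\omega(g)}$. It is shown in [Bo10b] that $f(T^\omega)=f(T)$. By contrast, the next theorem implies that for a typical reconstructible chain, $T_\bP^\omega$ is conjugate to $T_\bP$ for only finitely many outer automorphisms.

\begin{thm}
Let $\bP$ and $\bP'$ be as in theorem \ref{thm:main}, and suppose no $P_s$ is a permutation matrix. If $T_\bP^\omega$ is conjugate to $T_{\bP'}$ then $\omega(S)=hSh^{-1}$ for some $h\in G$.
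\end{thm}

\begin{proof}
We use the rank test for quartets from phylogenetics [AR06]. By assumption $T_\bP$ has a generating observable $\xi$, with at most $|A|$ values, that is Markov on the tree $\cT'$ with edges $\{g,\omega(s)g\}$. The identity map of $G$ identifies the end compactifications of $\cT$ and $\cT'$.

An edge of $\cT$ splits the ends into two sets $U$ and $U^c$. Suppose no edge of $\cT'$ gives the same splitting. Then the convex hulls of $U$ and $U^c$ in $\cT'$ meet. So some vertex $v$ lies on a $\cT'$-geodesic joining ends $z_1,z_2\in U$ and on another joining ends $z_3,z_4\in U^c$. After exchanging $z_3$ and $z_4$ if necessary, $v$ separates $\{z_1,z_3\}$ from $\{z_2,z_4\}$ in $\cT'$.

In $\cT$, the geodesics $z_1z_2$ and $z_3z_4$ are joined by a path that contains our edge. Call its endpoints $y$ and $y'$. Choose an outward edge $(g_j,t_jg_j)$ on the ray from $y$ or $y'$ to $z_j$, so far out that its branch lies in the component of $\cT'-\{v\}$ containing $z_j$. By lemma \ref{lem:core}, $V_s=\R^A$ for all $s$. Apply theorem \ref{thm:second} with $u_j$ the indicator of a state $a_j$. View both sides as matrices with rows $(a_1,a_3)$ and columns $(a_2,a_4)$.

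The matrices on the left have rank at most $|A|$, by conditional independence given $\xi_v$. The matrix on the right is $(Q_1\otimes Q_3)^{\top}D(Q_2\otimes Q_4)$. Here $Q_j$ is the invertible transition matrix from $y$ or $y'$ to $g_j$, and $D$ is diagonal with entries $\mu(\phi_y=a,\ \phi_{y'}=b)$. So $D$ has at most $|A|$ nonzero entries, and the transition matrix from $y$ to $y'$ is a permutation matrix. Each of its factors $P_s$ then has a stochastic inverse and is itself a permutation matrix. This is a contradiction.

We obtain an equivariant injection from the directed edges of $\cT$ to those of $\cT'$. It is a bijection, since both sets consist of $2r$ orbits. It preserves complements and inclusions of the corresponding sets of ends, so it comes from an equivariant isomorphism of the trees. Such an isomorphism has the form $g\mapsto hg$.
\end{proof}

\section{Proof of theorem \ref{thm:entropy}}\label{sec2}

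Seward [Se16] expressed $H-f$ as a sum of nonnegative information terms. Our decomposition is closer to the method of Cs\'oka, Harangi and Vir\'ag [CHV20], who reveal independent variables in a random order. Here it is the edges of the tree that are ordered at random.

\begin{proof}[Proof of theorem \ref{thm:entropy}]
For a finite subtree $\Lambda$, put $M(\Lambda):=|\Lambda|H(\psi)-H(\psi^\Lambda)$. Counting vertices gives $\sum_i|B_n\cup B_ns_i|-(2r-1)|B_n|=1$. Therefore
\begin{equation}\label{eqn:M}
H(\psi)-F(T,\psi^{B_n})=\sum_{i=1}^rM(B_n\cup B_ns_i)-(2r-1)M(B_n).
\end{equation}

Give the edges of $\cT$ independent uniform labels in $[0,1]$. For an edge $\alpha$, let $C_\alpha^-$ and $C_\alpha^+$ be the clusters of its two endpoints in the forest of edges with smaller labels. Define
$$J_\alpha(\Lambda):=\bE\big[I(\psi^{C_\alpha^-\cap\Lambda};\psi^{C_\alpha^+\cap\Lambda})\big].$$
This is nondecreasing in the subtree $\Lambda$, and it vanishes unless $\alpha\subset\Lambda$.

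Insert the edges of $\Lambda$ in the order of their labels. Each insertion merges two components $C,C'$. It lowers the sum of the entropies of the components by $I(\psi^C;\psi^{C'})$. That sum starts at $|\Lambda|H(\psi)$ and ends at $H(\psi^\Lambda)$. So, writing $J_j:=J_{\{e,s_j\}}$ and using invariance,
$$M(\Lambda)=\sum_\alpha J_\alpha(\Lambda)=\sum_{j=1}^r\sum_{g\in G}J_j(\Lambda g).$$
The right side of equation \ref{eqn:M} is thus
$$\sum_{j=1}^r\Big(\sum_{\{g,h\}}J_j(B_ng\cup B_nh)-(2r-1)\sum_{g\in G}J_j(B_ng)\Big),$$
where $\{g,h\}$ runs over the edges of $\cT$. Only finitely many terms are nonzero.

Root $\cT$ at $e$. If $g$ is the parent of $h$, use the bound $J_j(B_ng\cup B_nh)\ge J_j(B_ng)$. The root has $2r$ children and every other vertex has $2r-1$. Hence
$$H(\psi)-f(T,\psi)\ge H(\psi)-F(T,\psi^{B_n})\ge\sum_{j=1}^rJ_j(B_n).$$
Conditioning on the label of $\{e,s_j\}$ shows that $J_j(B_n)$ increases to $\int_0^1I_{s_j}(p)\,dp$. To finish, subtract $H(\psi)-F(T,\psi)=\sum_jI_{s_j}(0)$ from both sides.
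\end{proof}

\section{Proof of theorem \ref{thm:second}}\label{sec3}

The information that distant vertices carry about the root obeys a recursion. We first show that small errors, repeated at every step of this recursion, cannot destroy the information described by the spaces $V_s$. We then use theorem \ref{thm:entropy} to show that a change of generator introduces only small errors.

Write $\pi(u):=\sum_a\pi(a)u(a)$, give $\R^A$ the inner product of $L^2(\pi)$, and let $\Delta:=\{m\ge0:\pi(m)=1\}$. An {\em experiment} is a family $E=(E_a)_{a\in A}$ of probability measures on a standard Borel space. Let $\bar E:=\sum_a\pi(a)E_a$. The {\em likelihood vector} $m_E:=(dE_a/d\bar E)_{a\in A}$ is regarded as a random vector under $\bar E$. It takes values in $\Delta$ and has mean $\one$. Every law with these two properties comes from an experiment.

Write $E\succeq F$ if there is a Markov kernel $R$ with $E_aR=F_a$ for all $a$. Define
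$$\delta(E,F):=\sup\big\{\bE\chi(m_F)-\bE\chi(m_E)~:~\chi:\R^A\to\R\textrm{ convex and $1$-Lipschitz}\big\}.$$
Blackwell's theorem [Bl53] states that $E\succeq F$ if and only if $\delta(E,F)=0$. We identify experiments whose likelihood vectors have the same law. They then form a compact space under weak convergence. The function $\delta$ is continuous and satisfies the triangle inequality, and $d(E,F):=\max\{\delta(E,F),\delta(F,E)\}$ is a metric for this topology.

For experiments on a common space, let $\|E-F\|:=\sum_a\pi(a)\|E_a-F_a\|_1$. There is a constant $C$, depending only on $\pi$, such that
\begin{equation}\label{eqn:tv}
d(E,F)\le C\|E-F\|.
\end{equation}
Indeed, if $\chi$ is $1$-Lipschitz and $\chi(\one)=0$ then $\hat\chi(y):=\pi(y)\chi(y/\pi(y))$ is Lipschitz on $\{y\ge0\}$, uniformly in $\chi$. Also $\bE\chi(m_E)=\int\hat\chi\big((dE_a/d\nu)_a\big)\,d\nu$ for any dominating measure $\nu$. We write $E\succeq_\epsilon F$ if $\|ER-F\|\le\epsilon$ for some kernel $R$. Note that $E\succeq_\epsilon F\succeq F'$ implies $E\succeq_\epsilon F'$.

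Let $K(E)$ be the set of functions $a\mapsto\int z\,dE_a$ with $|z|\le1$. This compact convex set has support function $w\mapsto\bE|\langle w,m_E\rangle|$. Hence
\begin{equation}\label{eqn:K}
\textrm{every point of $K(F)$ is within distance $\delta(E,F)$ of $K(E)$.}
\end{equation}
The linear span of $K(E)$ equals the linear span of the support of $m_E$.

We need two operations. If $P$ is stochastic and $\pi P=\pi$, let $(PE)_a:=\sum_bP(a,b)E_b$. Its likelihood vector is $Pm_E$. Also let $(E\otimes F)_a:=E_a\otimes F_a$. Then $\bE\chi(m_{E\otimes F})=\bE\hat\chi(m_Em_F)$, where the two vectors are independent and are multiplied coordinatewise. Both operations are continuous and preserve $\succeq$.

For families $\fE=(E_s)_{s\in S}$ of experiments, interpret $\succeq$ and $\succeq_\epsilon$ coordinatewise, and take the maximum over $s$ in $\delta$ and $d$. Define
$$(\Phi_\theta\fE)_s:=P_s^\theta\bigotimes_{t\ne s^{-1}}E_t.$$
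Let $\fI$ be the family in which every experiment reveals the state. It is the largest family. The experiment $(\Phi_\theta^n\fI)_s$ observes $\bP^\theta$ on level $n$ of $G_s$. By the Markov property, this is equivalent to observing all levels from $n$ on. So by reverse martingale convergence, $\Phi_\theta^n\fI$ decreases to the family $\fE^\theta$ of tail experiments. It is a fixed point of $\Phi_\theta$, and it dominates every other fixed point. The span of $K(E_s^\theta)$ is $V_s(\theta)$.

For $0<\lambda<1$, the likelihood vector of $(\Phi_{\lambda\theta}\fE)_s$ is obtained from that of $(\Phi_\theta\fE)_s$ by the map
\begin{equation}\label{eqn:shrink}
m\mapsto\lambda m+(1-\lambda)\one.
\end{equation}
By Jensen's inequality, $\Phi_\theta\fE\succeq\Phi_{\lambda\theta}\fE$. So $\fE^\theta$ and $V_s(\theta)$ increase with $\theta$. Since $\R^A$ is finite dimensional, we can fix $\theta_0<p<1$ with $V_s(\theta_0)=V_s(p)=V_s$ for all $s$. Put $\Phi:=\Phi_p$ and $\fE^*:=\fE^{\theta_0}$.

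\begin{lem}\label{lem:convex}
Let $W$ be a bounded, mean zero random vector whose support spans a Euclidean space, and let $0<\lambda<1$. There is an $\eta>0$ with the following property. Suppose $W'$ is a bounded, mean zero random vector in that space, and $\bE\chi(W')\ge\bE\chi(W)-\eta$ for all convex $1$-Lipschitz $\chi$. Then $\bE\chi(W')\ge\bE\chi(\lambda W)$ for all convex $\chi$.
\end{lem}

\begin{proof}
We may assume that the dimension is positive. Let $D$ be the convex hull of the support of $W$. The origin is an interior point of $D$. So for some $\rho>0$, the closed $2\rho$-neighborhood of $\lambda D$ lies in $D$. By compactness there is a $\kappa>0$ such that $\Pr(|W-z|<\rho)\ge\kappa$ for every $z$ in the support. Let $\eta:=(1-\lambda)\kappa\rho$.

Let $\chi$ be convex. After subtracting an affine function, $\chi\ge0=\chi(0)$. Let $\chi_1$ be the supremum of the affine functions $\ell\le\chi$ that agree with $\chi$ at some point of $\lambda D$. Then $0\le\chi_1\le\chi$, and $\chi_1=\chi$ on $\lambda D$.

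Each such $\ell$ is nonnegative somewhere on $\lambda D$. So $\ell(z)\ge2\rho|\nabla\ell|$ for some $z$ in the support of $W$, and therefore $\bE\chi_1(W)\ge\kappa\rho|\nabla\ell|$. It follows that $\chi_1$ has Lipschitz constant at most $\bE\chi_1(W)/(\kappa\rho)$. The hypothesis now gives
$$\bE\chi(W')\ge\bE\chi_1(W')\ge\lambda\bE\chi_1(W)\ge\bE\chi_1(\lambda W)=\bE\chi(\lambda W).$$
\end{proof}

\begin{prop}\label{prop:stable}
For every $\gamma>0$ there exist $\epsilon>0$ and $n_0$ such that the following holds. If $\fE^{(0)}=\fI$ and $\fE^{(n+1)}\succeq_\epsilon\Phi\fE^{(n)}$ for all $n\ge0$, then $\delta(\fE^{(n)},\fE^*)\le\gamma$ for all $n\ge n_0$.
\end{prop}

\begin{proof}
Let $\pr_s$ be the orthogonal projection onto $V_s$, and define
$$\rho(\fF):=\max_s\bE\big|m_{F_s}-\pr_sm_{F_s}\big|.$$
This function is continuous and monotone for $\succeq$, and $\rho(\fE^p)=0$.

{\bf Claim}. There is an $\eta>0$ such that $\delta(\fF,\Phi\fE^*)\le\eta$ implies $\delta(\fF,\fE^*)\le\rho(\fF)$.

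To see this, fix $s$ and let $\one+W$ be the likelihood vector of $(\Phi\fE^*)_s$. By equation \ref{eqn:shrink}, the likelihood vector of $E_s^*$ has the law of $\one+\lambda W$, where $\lambda=\theta_0/p$. So the support of $W$ spans $V_s\cap\one^\perp$. Take $\eta$ from lemma \ref{lem:convex}, small enough to work for every $s$. The orthogonal projection of $m_{F_s}$ onto $V_s\cap\one^\perp$ is $W':=\pr_sm_{F_s}-\one$. If $\delta(\fF,\Phi\fE^*)\le\eta$ then $W'$ satisfies the hypothesis of the lemma. So for every convex $1$-Lipschitz $\chi$,
$$\bE\chi(m_{E_s^*})\le\bE\chi(\pr_sm_{F_s})\le\bE\chi(m_{F_s})+\rho(\fF).$$
This proves the claim.

The map $\Phi$ is continuous and monotone on a compact space. So after decreasing $\gamma$ we may assume
\begin{equation}\label{eqn:gamma}
\delta(\fF,\fE^*)\le\gamma\quad\Longrightarrow\quad\delta(\Phi\fF,\Phi\fE^*)\le\eta/2.
\end{equation}
Choose $n_0$ with $\rho(\Phi^{n_0}\fI)<\gamma/2$. Then $\rho(\Phi^{n_0}\fF)<\gamma/2$ for every family $\fF$.

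Next we construct families $\fF^{(n)}\preceq\fE^{(n)}$, starting with $\fF^{(0)}=\fI$. Given $\fF^{(n)}$, we have $\fE^{(n+1)}\succeq_\epsilon\Phi\fF^{(n)}$. By equation \ref{eqn:tv} there is a family $\fF^{(n+1)}\preceq\fE^{(n+1)}$ with
$$d(\fF^{(n+1)},\Phi\fF^{(n)})\le C\epsilon.$$
By uniform continuity of $\Phi$, the distance $d(\fF^{(n+n_0)},\Phi^{n_0}\fF^{(n)})$ tends to zero with $\epsilon$, uniformly in $n$ and in the sequence. So if $\epsilon$ is small then $\rho(\fF^{(n)})\le\gamma$ for all $n\ge n_0$. Since $\Phi^{n_0}\fI\succeq\fE^*$, we may also arrange that $\delta(\fF^{(n_0)},\fE^*)\le\gamma$ and $C\epsilon\le\eta/2$.

Suppose $n\ge n_0$ and $\delta(\fF^{(n)},\fE^*)\le\gamma$. Then $\delta(\fF^{(n+1)},\Phi\fE^*)\le\eta$ by equation \ref{eqn:gamma}. The claim gives $\delta(\fF^{(n+1)},\fE^*)\le\gamma$. The proposition follows by induction, because $\fE^{(n)}\succeq\fF^{(n)}$.
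\end{proof}

We now return to the action $T=T_\bP\times B$. Let $\beta$ be the Bernoulli coordinate at $e$, and let $\tphi$ be any $A$-valued observable. Perform bond percolation on $\cT$ with the parameter $p$ fixed above, independently of everything else. If the edge $\{g,sg\}$ is closed, set $O^n(g,s):=*$ for all $n\ge1$. If it is open, set
$$O^1(g,s):=\tphi_{sg},\qquad O^{n+1}(g,s):=\big(O^n(sg,t)\big)_{t\ne s^{-1}}.$$
Thus $O^n(g,s)$ records two things. The first is its {\em shape}, namely the open paths of length at most $n$ from $g$ into the branch $G_sg$. The second is the value of $\tphi$ at the end of each such path of length $n$.

\begin{lem}\label{lem:independent}
Let $(g_j,t_jg_j)$, $1\le j\le N$, be distinct edges leaving a finite subtree $\Lambda$, and let $\epsilon>0$. There is an $\epsilon'>0$ such that the following holds whenever $\mu(\tphi\ne\phi)<\epsilon'$. For every $n$, with $O_j:=O^n(g_j,t_j)$, the law of $(\phi^\Lambda,O_1,\ldots,O_N)$ is within $\ell^1$-distance $\epsilon$ of
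$$(x,o_1,\ldots,o_N)\mapsto\Pr(\phi^\Lambda=x)\prod_{j=1}^N\Pr(O_j=o_j\,|\,\phi_{g_j}=x_{g_j}).$$
\end{lem}

\begin{proof}
Let $\psi:=(\phi,\beta,\tphi)$. This observable is generating, so theorem \ref{thm:bowen} gives $f(T,\psi)=F(T,(\phi,\beta))$. As $\mu(\tphi\ne\phi)\to0$, we have $F(T,\psi)\to F(T,(\phi,\beta))$ and $I_s(0)\to I(\phi_e;\phi_s)$. By theorem \ref{thm:entropy} and monotonicity of $I_s$,
$$(1-p)\big(I_s(p)-I_s(0)\big)\le F(T,\psi)-f(T,\psi).$$
It follows that
$$\tau:=\max_s\big(I_s(p)-I(\phi_e;\phi_s)\big)\to0.$$

By the chain rule, the relative entropy of the first law in the lemma with respect to the second is
$$\sum_{j=1}^NI\big(O_j;\,\phi^\Lambda,O_1,\ldots,O_{j-1}\,\big|\,\phi_{g_j}\big).$$
The shapes of the $O_i$ are independent of one another and of $\psi^G$. So the $j$th term is the expectation of the corresponding mutual information $Z_j$ computed with all the shapes held fixed.

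Delete the edge $\{g_j,t_jg_j\}$ and let $C^-,C^+$ be the open clusters of $g_j$ and $t_jg_j$. Let $\Omega$ be the event that all edges inside $\Lambda$ are open. On $\Omega$, the cluster $C^-$ contains $\Lambda$ and all vertices observed by the $O_i$ with $i\ne j$. The cluster $C^+$ contains all vertices observed by $O_j$. So on $\Omega$,
$$Z_j\le I(\psi^{C^+};\psi^{C^-}\,|\,\phi_{g_j})\le I(\psi^{C^+};\psi^{C^-})-I(\phi_{t_jg_j};\phi_{g_j}).$$
The right side is always nonnegative and has expectation at most $\tau$. The event $\Omega$ is independent of the shapes, so $p^{|\Lambda|-1}\bE[Z_j]\le\tau$. This bound does not depend on $n$. Pinsker's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:second}]
Let $\fE^{(0)}:=\fI$. For $n\ge1$, let $E_s^{(n)}$ consist of the conditional laws of $O^n(e,s)$ given $\phi_e$. Given $\epsilon>0$, we claim that if $\mu(\tphi\ne\phi)$ is small enough then $\fE^{(n+1)}\succeq_\epsilon\Phi\fE^{(n)}$ for all $n\ge0$.

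Let $n\ge1$ and put $Q:=P_s\bigotimes_{t\ne s^{-1}}E_t^{(n)}$. Let $Q'$ consist of the conditional laws of $(O^n(s,t))_{t\ne s^{-1}}$ given $\phi_e$. Lemma \ref{lem:independent}, with $\Lambda=\{e,s\}$, gives $\|Q'-Q\|\le\epsilon$. Modify $O^{n+1}(e,s)$ by replacing the value $*$ with an independent sample from $\bar Q$. The resulting experiment is $pQ'+(1-p)\bar Q$. It is within $\epsilon$ of $pQ+(1-p)\bar Q=(\Phi\fE^{(n)})_s$. For $n=0$ the same argument applies, with $2r-1$ copies of $\tphi_s$ in place of $(O^n(s,t))_t$. This proves the claim.

Now fix $k$. Take $\epsilon$ and $n_0$ from proposition \ref{prop:stable} with $\gamma=1/k$. Since $\xi$ is generating, there are $R$ and a function $\tphi$ of $\xi^{B_R}$ such that $\mu(\tphi\ne\phi)$ is less than $1/k$ and is small enough for the claim. Choose $n>\max(n_0,R)$, and write $O_k(g,s)$ for the corresponding variable $O^n(g,s)$. Because $n>R$, it depends only on $\xi^{G_sg}$ and on the states of the edges meeting $G_sg$.

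Let $u\in V_s$. It is a scalar multiple of a point of $K(E_s^*)$. By proposition \ref{prop:stable} and equation \ref{eqn:K}, there are uniformly bounded functions $z_k^{s,u}$ such that
\begin{equation}\label{eqn:unbiased}
\lim_{k\to\infty}\bE\big[z_k^{s,u}(O_k(e,s))\,\big|\,\phi_e=a\big]=u(a)\qquad\textrm{for all }a\in A.
\end{equation}
Let $Y_k^{s,u}$ be the average of $z_k^{s,u}(O_k(e,s))$ over the percolation. It is a function of $\xi^{G_s}$.

For distinct edges leaving a finite subtree, the variables $O_k(g_j,t_j)$ involve disjoint sets of edges. Therefore
$$\bE\Big[\prod_jY_k^{t_j,u_j}\circ T_{g_j}\Big]=\bE\Big[\prod_jz_k^{t_j,u_j}(O_k(g_j,t_j))\Big].$$
By lemma \ref{lem:independent} and equation \ref{eqn:unbiased}, this tends to $\bE[\prod_ju_j(\phi_{g_j})]$.
\end{proof}

\section{Proofs of theorems \ref{thm:main} and \ref{thm:core}}\label{sec4}

A unital subalgebra of $\R^A$ consists of the functions that are constant on the blocks of some partition of $A$. The partition defines a lumping exactly when the subalgebra is invariant under every $P_s$. The next lemma uses the assumption $r\ge2$.

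\begin{lem}\label{lem:algebra}
Let $D$ be a finite set and let $(Q_s)_{s\in S}$ be invertible linear maps of $\R^D$. Let $L_s\subset\R^D$ be subspaces containing $\one$. Suppose that $Q_s(\prod_{t\ne s^{-1}}w_t)\in L_s$ whenever $w_t\in L_t$. Then all the $L_s$ are equal to a single unital subalgebra, which is invariant under every $Q_s$.
\end{lem}

\begin{proof}
Let $M_s$ be the span of the products $\prod_{t\ne s^{-1}}w_t$. If $t\ne s^{-1}$ then $L_t\subset M_s$, so $\dim L_t\le\dim M_s\le\dim L_s$. The condition $t\ne s^{-1}$ is symmetric in $s$ and $t$. So equality holds and $L_t=M_s$.

Given $t\ne t'$, there is an $s$ with $s^{-1}\notin\{t,t'\}$. Hence $L_t=M_s=L_{t'}$. This common space $L$ satisfies $L\cdot L\subset M_s=L$ and $Q_sL\subset L$.
\end{proof}

\begin{lem}\label{lem:core}
Let $\bP$ be nonsingular.
\begin{enumerate}
\item The spaces $V_s$ are all equal to one invariant unital subalgebra. So identifying states that are not stably separated is a lumping, and $V_s$ consists of all functions on the core.
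\item The core is completely reconstructible.
\item Every lumping of $\bP$ onto a completely reconstructible chain factors through the core.
\end{enumerate}
\end{lem}

\begin{proof}
The matrix $P_s^p$ is invertible, because it fixes $\one$ and equals $pP_s$ on $\one^\perp$. Since $\fE^p=\Phi_p\fE^p$, the spaces $V_s=V_s(p)$ satisfy the hypothesis of lemma \ref{lem:algebra} with $Q_s=P_s^p$. This proves (1).

The measure $(E_s^p)_a$ depends only on the image of $a$ in the core. So $\fE^p$ descends to a family of experiments on the core, and this family is fixed by the map $\Phi_p$ of the core. It is therefore dominated by the tail experiments of the core. As it distinguishes every two states of the core, so do they. This proves (2).

If $q$ lumps $\bP$ onto $\bar\bP$, then it maps the chain $\bP^\theta$ started at $a$ to the chain $\bar\bP^\theta$ started at $q(a)$. So $a$ and $b$ are stably separated whenever $q(a)$ and $q(b)$ are. This proves (3).
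\end{proof}

\begin{prop}\label{prop:lump}
Suppose $T_\bP\times B$ is conjugate to $T_{\bP'}\times B'$, where $\bP$ is nonsingular and $B,B'$ are Bernoulli shifts. Then the rank of each $P'_s$ is at least the number of states in the core of $\bP$. If $\bP'$ is nonsingular then it lumps onto the core of $\bP$.
\end{prop}

\begin{proof}
Identify the two actions. Let $\phi'$ be the state of $\bP'$ at $e$, with values in $A'$ and law $\pi'$. Apply theorem \ref{thm:second} with $\xi$ the pair consisting of $\phi'$ and the coordinate of $B'$ at $e$. Fix a basis of $V_s$. After passing to a subsequence, the limit
$$h_su(a'):=\lim_{k\to\infty}\bE[Y_k^{s,u}\,|\,\phi'_e=a']$$
exists for all $s$, all $a'$ and all $u$ in the basis. Extend $h_s$ to a linear map $V_s\to\R^{A'}$.

Let $(g_j,t_jg_j)$ be distinct edges leaving a finite subtree $\Lambda$. Given $(\phi')^\Lambda$, the restrictions of $\xi^G$ to the branches $G_{t_j}g_j$ are independent, and the law of the $j$th one depends only on $\phi'_{g_j}$. So theorem \ref{thm:second} and multilinearity give
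\begin{equation}\label{eqn:moments}
\bE\Big[\prod_ju_j(\phi_{g_j})\Big]=\bE\Big[\prod_j(h_{t_j}u_j)(\phi'_{g_j})\Big]\qquad\textrm{for all }u_j\in V_{t_j}.
\end{equation}

Let $D:=A\sqcup A'$, and write elements of $\R^D$ as pairs $(u,u')$. Let $Q_s:=P_s\oplus P'_s$. Let $(L_s)_{s\in S}$ be the smallest family of subspaces of $\R^D$ with these two properties:
\begin{enumerate}
\item $L_s$ contains $\one$ and $(u,h_su)$ for all $u\in V_s$;
\item $Q_s(\prod_{t\ne s^{-1}}w_t)\in L_s$ whenever $w_t\in L_t$.
\end{enumerate}
By induction and the Markov property, $L_s$ is spanned by pairs of the form
$$\Big(\bE\Big[\prod_ju_j(\phi_{g_j})\,\Big|\,\phi_e=\cdot\,\Big],\ \bE\Big[\prod_j(h_{t_j}u_j)(\phi'_{g_j})\,\Big|\,\phi'_e=\cdot\,\Big]\Big).$$
Here the edges $(g_j,t_jg_j)$ are distinct, end in $G_s$, and leave a finite subtree of $\{e\}\cup G_s$ that contains $e$. A product of such pairs for distinct $s$ has the same form, using the union of the subtrees. So equation \ref{eqn:moments} implies
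\begin{equation}\label{eqn:balance}
\pi(v)=\pi'(v')\qquad\textrm{whenever }(v,v')=\prod_{s\in S}w_s\textrm{ with }w_s\in L_s.
\end{equation}

Suppose $u\in V_s$ and $P'_sh_su=0$. Put $v:=P_su$. Then $(v,0)=Q_s(u,h_su)\in L_s$. By lemma \ref{lem:core}, $v\in V_t$ for all $t$, so $(v,h_tv)\in L_t$. Taking $t\ne s$ in equation \ref{eqn:balance} gives $\pi(v^2)=0$, and hence $u=0$. So $P'_sh_s$ is injective. This proves the statement about ranks.

Now suppose $\bP'$ is nonsingular. By lemma \ref{lem:algebra}, each $L_s$ is the algebra of functions constant on the blocks of a single partition of $D$. By equation \ref{eqn:balance}, every block $C$ satisfies $\pi(C\cap A)=\pi'(C\cap A')$. In particular every block meets both $A$ and $A'$. The algebra is invariant under each $P_s\oplus P'_s$, so $\bP$ and $\bP'$ lump onto one and the same chain on the set of blocks. Every $u\in V_s$ is constant on each set $C\cap A$. So this common chain lumps onto the core of $\bP$.
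\end{proof}

\begin{proof}[Proof of theorem \ref{thm:core}]
By proposition \ref{prop:lump}, $\bP'$ lumps onto the core of $\bP$. By parts (2) and (3) of lemma \ref{lem:core}, the core of $\bP'$ lumps onto the core of $\bP$. By symmetry the two cores have the same number of states, so this lumping is a relabeling.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
A relabeling clearly induces a conjugacy. Conversely, suppose the actions are conjugate. Since $\bP$ is its own core, proposition \ref{prop:lump} shows that each $P'_s$ has rank at least $|A|\ge|A'|$. So $|A'|=|A|$ and $\bP'$ is nonsingular. By the same proposition $\bP'$ lumps onto $\bP$, and this lumping is bijective.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:ae}]
The singular chains form an algebraic subset of the polytope. It is proper because we may take $P_s=I$.

Consider a partition of $A$ with at least two blocks, one of which, $C$, contains distinct states $a,b$. The chains for which this partition defines a lumping satisfy a system of linear equations. Not every chain does. Indeed, choose $u$ with $\pi(u)=0$ and $u(a)\ne u(b)$. For small $\epsilon>0$, take
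$$P_{s_1}(c,c'):=\pi(c')\big(1+\epsilon u(c)(1_C(c')-\pi(C))\big).$$
Then $P_{s_1}1_C$ takes different values at $a$ and $b$. So almost every chain is nonsingular and has a core that is either a point or the whole chain.

If $\bP$ is reconstructible and its core is a point, then no $\bP^\theta$ with $\theta<1$ is reconstructible. So the Borel set of such chains meets each ray from $\Pi$ at most once. By Fubini's theorem it has measure zero. The last assertion of the corollary is theorem \ref{thm:main}.
\end{proof}

\end{document}
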